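# Directed Shortest Paths on the Word RAM in $O(m(\log\log\log n)^6)$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a Las Vegas algorithm for single-source shortest paths in directed graphs with nonnegative word-size integer weights. Its expected running time is $O(n+m(\log\log\log n)^6)$ for every word length. On sparse graphs this improves Thorup's $O(n\log\log n)$ bound and the $O(n\sqrt{\log\log n})$ expected bound that follows from Han–Thorup sorting. Directed shortest paths can therefore be computed faster than we know how to sort integers.

## 1. Introduction

The input is a directed graph with $n$ vertices, $m$ edges, weights in $\{0,\dots,2^w-1\}$, and a source $s$. We want all distances from $s$. The model is the word RAM with word length $w\ge\log n$ and the standard operations, including multiplication. Logarithms are base 2.

**Previous results.** Thorup [Tho99] solved the undirected problem in linear time. For directed graphs the best bounds are these.

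| Time | Type | Source |
|---|---|---|
| $O(n+m\log w)$ | deterministic | Hagerup [Hag00] |
| $O(m+n\log\log\min\{n,W\})$, for maximum weight $W$ | deterministic | Thorup [Tho04] |
| $O(n+m\sqrt{\log\log n})$ | expected | Han and Thorup [HT02], with [Tho07] |

The 2026 paper [DMSY26] still cites [Tho04] as the state of the art for integer weights. Orlin and Végh [OV20] obtain linear time per source, but only after $O(m\sqrt n\log n)$ preprocessing.

For real weights, Duan et al. [DMMSY25] beat comparison sorting on sparse directed graphs. Their bound has since been lowered to $O(n\sqrt{\log n}\,(\log\log n)^{1/4})$ [DMSY26, GZ26]. These results leave open the corresponding word RAM question: can directed shortest paths beat the best *integer* sorting bound? We answer yes.

> **Theorem 1.** Exact distances and a shortest-path tree can be computed in $O(n+m(\log\log\log n)^6)$ expected time. The output is always correct.

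For $m=O(n)$, the overhead above linear time drops exponentially. The algorithm is randomized and does not reach linear time. Thorup's bound remains better once $m/n$ is close to $\log\log n$.

A recent preprint [GH26] states an $O(m+n\log\log\log n)$ shortest-path bound. I have seen only an excerpt, which suggests the undirected real-weight setting but omits the theorem's hypotheses. The comparison above assumes that it does not cover directed graphs.

**The idea.** Chan and Pătraşcu [CP10] speed up offline point location by avoiding the online search problem. They work on few-bit approximations, packed so that one word operation serves many objects. They measure progress by either the number of objects in an interval or its length. We use similar packing in one step of our method for avoiding Dijkstra's priority queue.

We sweep a tree of nested distance intervals. A vertex must be located more precisely only while it can reach many vertices along edges that are short relative to the current interval. Such a vertex can usually reach a random *landmark*. We attach it to one, and pay for exact queue operations essentially only at landmarks.

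The main difficulty is to maintain these attachments as edges disappear. We cover the graph by small overlapping pieces. Each piece, with weights replaced by their numbers of digits, fits in one word, so one table lookup reroutes all its vertices. A rank rule ensures that every attachment crosses only $O((\log\log\log n)^3)$ pieces.

**Other ideas used.** Bucketing by edge scale comes from [Din78, Tho99, Hag00]. Sending few vertices through the queue comes from [DMSY23, DMMSY25]. Our monotone hop bounds follow [ES81]. Our pieces use ball growing [AP90] with overlapping padding, as in [HJS25, Li25]. Lemma 4 adapts the pointer technique of [Ita88].

## 2. Preliminaries

We use universal hashing and three published tools.

* **Thorup queues** [Tho04]. There is a linear-space integer priority queue with constant-time insert, find-min and decrease-key. With $q$ keys, delete takes $O(\log\log q)$ time.
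* **Small sets** [PT14]. A set of $w^{O(1)}$ words can be kept in linear space with constant-time insert, delete, predecessor, rank and select. The most significant bit of a word can also be found in constant time [FW93].
* **Wide words** [AHNR98, Tho07]. If $w\ge(\log q)^{2+\varepsilon}$ for a fixed $\varepsilon>0$, there is a priority queue for $q$ keys with constant expected time per operation.

Numbers of $O(w)$ bits are handled with constant overhead.

### Normalization

Remove unreachable vertices, loops and redundant parallel edges. Using zero-weight edges, reduce all out-degrees to at most 2. The resulting graph has $N=O(\min\{m+1,n^2\})$ vertices. We assume that $N$ exceeds a large constant.

After increasing $w$ by a constant factor, we have $w\ge\log N$. If $w>\log^3N$, Dijkstra's algorithm with the wide-word queue takes linear expected time. So assume $\log N\le w\le\log^3N$. Put
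$$K=\lceil\log\log N\rceil,\qquad k=K^3,\qquad r=\lceil\log k\rceil .$$
Our goal is expected time $O(Nr^6)$.

Let $B$ be the least power of two that is at least $w^3$. Replace each weight $c_0(e)$ by $c(e)=B(Nc_0(e)+1)$. All weights are now at least $B$. An original distance is the new distance divided by $BN$ and rounded down.

Let $L$ be least with $B^{L-1}>2N^2B2^w$. Then $B^{L-1}$ exceeds the total edge weight, and $L\le w$. Choose $\sigma$ uniformly from $\{0,\dots,B^{L-1}-1\}$ and define
$$d(v)=\sigma+\operatorname{dist}(s,v).$$

The *level* $\lambda(e)$ of an edge is the number of base-$B$ digits of $c(e)$. Thus $2\le\lambda(e)\le L-1$. An edge is *$j$-short* if $\lambda(e)<j$, that is, if $c(e)<B^{j-1}$.

### Cells

For $0\le j\le L$, a *cell of level $j$* is an integer interval $I=[aB^j,(a+1)B^j)\subseteq[0,B^L)$. Write $\operatorname{start}(I)$ and $\operatorname{end}(I)$ for its endpoints, and $I_j(x)$ for the level-$j$ cell containing $x$.

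The cells form a tree, which we sweep depth-first from left to right. Each cell has two *events*, its opening and its closing. A cell is *opened* from the start of its opening onward. "Earlier" and "later" compare cells by opening time. We use the following fact repeatedly.

> **(F1)** If $I$ is no later than $J$ and $\operatorname{end}(I)>\operatorname{start}(J)$, then $J\subseteq I$.

Sections 3–5 describe a sweep that visits every event. Section 6 shows how to skip the events at which nothing happens.

### Offers

At the start, $s$ receives the *offer* $\sigma$. When a vertex $u$ is settled, each edge $(u,v)$ makes the offer $d(u)+c(u,v)$ to $v$. The *label* $\delta(v)$ is the least offer received by $v$, or $\infty$ if there is none.

An offer is *good* if all its base-$B$ digits are less than $B-w$. Otherwise it is *bad*. Every offer is $\sigma$ plus a fixed number below $B^{L-1}$. Its top digit is therefore at most 1, and its other digits are uniform. So it is bad with probability at most $Lw/B\le1/w$.

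Looking at digit $j-1$ gives our second fact.

> **(F2)** Suppose that $y$ has received a good offer $x$, and that $y$ reaches $v$ by at most $w$ edges, all $j$-short, where $1\le j\le L$. Then $d(v)<\operatorname{end}(I_j(x))$.

## 3. Retiring and settling vertices

Every vertex is initially *live*. During the opening of some cell $J$ of level at least 1, it is *retired at $J$*. It is *settled* later. We write $J(v)$ for the cell at which $v$ is retired, and $j(v)$ for its level.

Retirements will obey four rules.

* **(R1)** $d(v)\in J(v)$.
* **(R2)** When $u$ is retired, the head of each $j(u)$-short edge leaving $u$ is already retired or is retired simultaneously.
* **(R3)** Every $v$ is retired by the end of the opening of $I_1(d(v))$.
* **(R4)** The vertices retired at a level-$j$ cell are partitioned into *blocks* of size at most $k$, with *heights* in $\{1,\dots,k\}$. Every $j$-short edge between two of these blocks goes to a smaller height.

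By (R3), once a cell $J$ of positive level is opened, every live vertex has $d(v)\ge\operatorname{start}(J)$.

**Settling.** At the closing of a cell $I$ with parent $J$, call a vertex *eligible* if it is unsettled, was retired at $J$, and has its label in $I$. While eligible vertices exist, take a highest block that contains one, and settle its eligible vertex of least label.

**Lemma 2.** As long as (R1)–(R4) have held, the following statements hold.

1. A retired vertex $v$ is settled at the closing of $I_{j(v)-1}(d(v))$, with $\delta(v)=d(v)$.
2. An offer $x$ to a live vertex is made before $I_1(x)$ opens.
3. If $v$ is live when $I_1(d(v))$ opens, it has received the offer $d(v)$.

*Proof.* (1) We use induction over closings. Consider the closing of $I$, with parent $J$. Let $U$ be the set of vertices retired at $J$ whose $d$-value lies in $I$. By induction, every eligible vertex belongs to $U$.

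Let $v\in U\setminus\{s\}$, and let $u$ precede $v$ on a shortest path. By (R3), $u$ is retired. Put $I'=I_{j(u)-1}(d(u))$.

* If $(u,v)$ is not $j(u)$-short, then $\operatorname{end}(I')\le d(v)$. So $I'$ closed before $I$.
* If $(u,v)$ is $j(u)$-short, then $J$ is no later than $J(u)$ by (R2). By (R1) and (F1), $J(u)\subseteq J$. Hence the level of $I'$ is at most that of $I$. Since $d(u)<d(v)$, either $I'$ closed before $I$ or $I'=I$.

Thus either $u$ was settled at an earlier event, or $u\in U$ and the edge is $j(v)$-short.

Walking backward from any unsettled $v\in U$, we therefore find an unsettled $v'\in U$ with $\delta(v')=d(v')$. It reaches $v$ by $j(v)$-short edges within $U$. Since $v'$ is eligible, the loop does not stop before all of $U$ is settled.

Suppose that the loop selects $v$. Its block is highest among those containing an eligible vertex. By (R4), $v'$ lies in the same block. Hence $\delta(v)\le\delta(v')=d(v')\le d(v)$, and the label of $v$ is correct.

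(2) The claim is clear for the initial offer. Suppose that $u$ offers $x$ to a live vertex at the closing of $I'=I_{j(u)-1}(d(u))$. By (R2), the edge is not $j(u)$-short, so $x\ge\operatorname{end}(I')$. Also $x\ge d(u)+B$, so $d(u)\notin I_1(x)$. Neither cell contains the other, and so $I_1(x)$ lies to the right of $I'$.

(3) For $v\ne s$, its predecessor $u$ satisfies $d(u)\le d(v)-B$. By (R3), $u$ is already retired. The argument for (2) shows that $I_{j(u)-1}(d(u))$ has closed. Now apply (1). ∎

It remains to retire vertices according to the four rules.

## 4. A shallow forest

Make each vertex a *landmark* independently with probability $1/K$. The algorithm will *cut* some edges. Cutting affects only the structure in this section, and cut edges still make offers.

Let $H$ be the graph of live vertices and uncut edges between them. Let $H_j$ be its subgraph of $j$-short edges. Let $\operatorname{hop}(v)$ be the least number of edges on a path in $H$ from $v$ to a landmark, or $\infty$ if there is none. Since $H$ only shrinks, $\operatorname{hop}(v)$ never decreases.

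### 4.1 Stages and pieces

Set $h_0=0$ and $h_1=1$. For $i\ge1$, set
$$\rho_i=\lfloor(h_i-1)/r\rfloor,\qquad h_{i+1}=h_i+\rho_i+1 .$$
Let $S$ be least with $h_S\ge k$. Since $h_{i+1}\ge(1+1/r)h_i$, we have $S=O(r^2)$.

Each live vertex has a *stage* in $\{0,\dots,S\}$. Landmarks stay at stage 0, and all other vertices start at stage 1. We maintain
$$\operatorname{hop}(v)\ge h_{\operatorname{stage}(v)}.\tag{H}$$

For each stage $i$, each vertex also has a *rank* $\operatorname{rk}_i(v)\in\{0,\dots,r\}$, initially 0. If this rank is positive, the vertex has a *home* piece for stage $i$. There are three kinds of live vertex.

* *Anchored* vertices are the landmarks and the vertices *promoted* below. They stay anchored until they retire.
* An unanchored vertex at stage $i$ with $\operatorname{rk}_i(v)>0$ is a *member* of its home for stage $i$.
* Every other live vertex is *waiting*.

The following procedure is called on a waiting vertex $v$ at stage $i$, during the opening of a cell $J$ of level $j\ge2$.

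**Explore$(v)$ when $i<S$.** For $t=0,1,\dots$, compute the set $A_t$ of vertices reachable from $v$ in $H_j$ by a path with at most $t\rho_i$ edges, all of whose vertices have $\operatorname{rk}_i\le t$. Thus $\{v\}=A_0\subseteq A_1\subseteq\cdots$.

If a search finds $k$ vertices, promote $v$ and stop. Otherwise take the first $t\ge1$ with $|A_t|\le2|A_{t-1}|$. One of these outcomes occurs by $t=r$, because $2^r\ge k$. In the second case:

1. Cut every edge of $H$ that has its tail in $A_t$ and is not $j$-short.
2. Create a *piece* $X$ consisting of $A_t$, the edges of $H$ with tail in $A_t$, and their heads.
3. For each $u\in X$, fix $q_X(u)=i+1$ if $\operatorname{rk}_i(u)>t$, and $q_X(u)=i$ otherwise.
4. For each $u\in A_{t-1}$, set $\operatorname{rk}_i(u)=t$ and make $X$ its home for stage $i$.

From then on, a vertex or edge that leaves $H$ also leaves $X$.

**Explore$(v)$ when $i=S$.** Search for the set $Z$ reachable from $v$ in $H_j$. If the search finds $k$ vertices, promote $v$ and stop.

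Otherwise, take the strongly connected components of $H_j[Z]$ as blocks. The height of a block is one plus the greatest height of another block that it enters by a $j$-short edge, or 1 if there is none. Here we consider the blocks of $Z$ and those previously retired at $J$. If a height exceeds $k$, discard the new blocks and promote $v$. Otherwise retire $Z$ at $J$.

**Total size.** A piece has $O(|A_t|)$ vertices and edges, and fewer than $3k$ vertices. Step 4 strictly raises at least $|A_t|/2$ ranks. Hence the total size of all pieces ever created is $O(M)$, where
$$M=NrS=O(Nr^3).$$
The sets $A_t$ grow geometrically until the last one. So a search costs time proportional to the size of the new piece or the retired set, or $O(k)$ if it ends in a promotion.

**Advancing.** A vertex $u\in X$ is a *blocker* of $X$ while $\operatorname{stage}(u)<q_X(u)$. The set of blockers only shrinks. A member of $X$ is never a blocker of $X$. Whenever a member cannot reach a blocker within $X$, we raise its stage by one.

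**Lemma 3.** Advancing preserves (H).

*Proof.* Let $X$ have been created at stage $i$ with parameter $t$, and let $v_0$ be the advancing member. The set $A_t$ contains no landmark, since $t\rho_i<h_i$ and its center satisfied (H).

Take any path $v_0,v_1,\dots$ in $H$ to a landmark. Let $v_a$ be its first vertex outside $A_t$. The prefix ending at $v_a$ lies in $X$, so $v_a$ is not a blocker.

If $q_X(v_a)=i+1$, then $\operatorname{hop}(v_a)\ge h_{i+1}$, and the path is long enough.

Otherwise, all of $v_0,\dots,v_a$ had rank at most $t$ when $X$ was created. The edges between them survived step 1, so they belonged to the graph $H_j$ searched at that time. Since $v_0\in A_{t-1}$ and $v_a\notin A_t$, we get $a\ge\rho_i+1$. Also $\operatorname{hop}(v_a)\ge h_i$. The path therefore has at least $\rho_i+1+h_i=h_{i+1}$ edges. ∎

In particular, a retired set $Z$ contains no landmark, because $|Z|<k\le h_S$.

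### 4.2 Routing inside a piece

**Lemma 4.** In a piece $X$ of initial size $z$, we can maintain disjoint, possibly empty *classes* $T_u$, one for each blocker $u$, with these properties.

* The classes cover exactly the vertices that can reach a blocker.
* Every vertex of $T_u$ reaches $u$ within $X[T_u]$.
* The graphs $X[T_u]$ change $O(z)$ times in total.

*Proof.* For each blocker $u$, add a new sink $\hat u$ and an edge $(u,\hat u)$. Every update is now a sequence of edge deletions, and there are $O(z)$ deletions in total. Call a vertex *useful* if it reaches a new sink.

In every useful strongly connected component other than a new sink, keep one *chosen* edge that leaves the component and has a useful head. Following chosen edges from component to component ends at a sink $\hat u$. This defines the classes and gives the first two properties.

After a deletion, keep each chosen edge unless it was deleted or its head is no longer useful. Components only split, so each still has at most one chosen edge. Choose an edge for every component that needs one. A discarded edge can never be chosen again, so there are $O(z)$ choices in total.

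If the tail of the deleted edge was in no class, nothing changes. Otherwise, let $T$ be its class. Vertices in other classes keep their routes. Another class can gain vertices only through a newly chosen edge that enters it or its sink. So the number of changed classes is at most one plus the number of new choices. ∎

### 4.3 The forest and its keys

The forest contains every live vertex, and a *port* $(X,u)$ for every blocker $u$ of every piece $X$. The parent of a member of $X$ in class $T_u$ is the port $(X,u)$.

Divide the ports of each vertex $u$ into batches of $k$, in order of creation. Ports in the first batch have parent $u$. Each later batch has a new *overflow node* as its parent. Ports and overflow nodes of $u$ are said to *belong to* $u$, as is $u$ itself. They disappear when $u$ retires.

The roots are the waiting vertices, the anchored vertices and the overflow nodes. We call the last two kinds *anchors*.

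Suppose that a member $v$ at stage $i$ has grandparent $u$. Since $u$ is a blocker, either its stage is below $i$, or its stage is $i$ and $\operatorname{rk}_i(u)>\operatorname{rk}_i(v)$. So the parent relation is acyclic, and its depth is at most
$$D=2(S+1)(r+1)=O(r^3).$$

Each node has a *key*, which is either a cell or $\infty$. The value $\infty$ is later than every cell, and is the key whenever no finite candidate exists.

* The key of a vertex is the earliest among its children's keys and $I_1(x)$, where $x$ is its least good offer.
* The key of an overflow node is the earliest of its children's keys.
* For a port $(X,u)$, take a child $v$ with earliest key $I$. Take the lexicographically first path with fewest edges from $v$ to $u$ in $X[T_u]$. The port's key is the smallest cell containing $I$ whose level is at least that of every edge on this path.

A parent's key is never later than a child's key.

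Unwinding the definition gives a **witness** for each finite key. It consists of a good offer $x$ to a live vertex $y$, and a walk in $H$ from $y$ to the vertex to which the node belongs. The walk has at most $3kD$ edges. The key equals $I_\ell(x)$, where $\ell$ is the greatest edge level on the walk, or 1 if the walk is empty. For large $N$,
$$3kD+k\le w.$$
Hence (F2) applies to a witness, even after we extend it by $k$ edges.

**Lemma 5.** Over the whole execution, the forest and its keys can be maintained in $O(MD)$ time. A node becomes a root, or a root changes its key, $O(M)$ times. The start of a witness and its first edge of greatest level can be found in $O(D)$ time.

*Proof.* Each vertex and overflow node keeps its at most $k$ children in a small set ordered by key. Each piece does the same for its members. Ties are broken by node identifier.

The *state* of a piece records, using local vertex numbers:

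* its graph and edge levels;
* its blockers and chosen edges;
* its members and their order by key.

The state has $K^{O(1)}=o(\log N)$ bits. We can therefore tabulate all required operations on states in $2^{K^{O(1)}}=N^{o(1)}$ time.

A lookup performs an update from Lemma 4, or repositions a member using its rank in the small set. Further lookups list the changed classes and the members without a class, in constant time each. A lookup also gives a port's earliest child and the first edge of greatest level on that child's path. Thus one key can be recomputed in constant time.

Keep lists of the pieces that contain each vertex and edge. Group the occurrences of a vertex by the value $q_X$. Each occurrence is deleted at most once, stops being a blocker at most once, and starts and stops being a member at most once. By Lemma 4, there are $O(M)$ structural changes in total, including all advances. There are also $O(N)$ offers.

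After an offer, cut, retirement or exploration, first complete all resulting structural changes. Then recompute keys along the path from each affected node to its root. This gives correct keys, since every node is recomputed after the last recomputation of each of its children. There are $O(M)$ such walks. Each costs $O(D)$ and ends at one root.

To inspect a witness, follow earliest children downward, using one lookup at each port. ∎

## 5. The algorithm

At the opening of a cell $J$ of level $j\ge1$, perform the following actions until none applies.

* **(A)** If $j=1$ and a live vertex has a bad offer in $J$, retire it at $J$.
* **(B)** If a root has an opened key $I$, consider its witness. If $I$ has level 1, retire the start of the witness at $I$. Otherwise cut the first edge of greatest level on the witness.
* **(C)** If a waiting vertex $v$ has its key strictly inside $J$, call Explore$(v)$.

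A vertex retired by (A) or (B) forms its own block, of height 1. At a closing, settle vertices as in Section 3, then perform (B) until it no longer applies.

Every action cuts an edge, retires or promotes a vertex, or raises a rank. So every event terminates. At its end no root has an opened key, and hence no node has one.

**Lemma 6.** Rules (R1)–(R4) hold. In addition:

> **(R5)** When an edge $e$ with tail $u$ is cut, some opened cell $I$ of level at most $\lambda(e)$ satisfies $d(u)<\operatorname{end}(I)$.

*Proof.* We use induction over the execution, so Lemma 2 applies to everything that has already happened. By (F1), rule (R5) implies:

> **(∗)** During the opening of a level-$j$ cell $J$, no $j$-short edge whose tail $u$ has $d(u)\ge\operatorname{start}(J)$ has been cut.

Indeed, the cell given by (R5) would contain $J$ while having level less than $j$.

*Level-1 retirements.* In (B), the witness's offer was made before $I$ opened, by Lemma 2(2). Its recipient is still live. Since no node has an opened key at the end of an event, the current event must be the opening of $I$.

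In both (A) and (B), the offer bounds the $d$-value from above, and (R3) bounds it from below. This gives (R1). Rules (R2) and (R4) hold because no edge is 1-short.

*Cuts in (B).* Let $\ell$ be the level of $I$. The cut edge has level $\ell$, and all preceding edges of the witness are $\ell$-short. So (F2) gives (R5).

*Explorations.* The key of $v$ is strictly inside $J$. Thus its witness's offer lies in $J$, and all its edges are $j$-short. Every vertex of $A_t$ or $Z$ is reachable from $v$ by fewer than $k$ further $j$-short edges. By (F2) and (R3), its $d$-value lies in $J$.

This gives (R5) for the cuts in step 1, and (R1) for $Z$. By (∗), every $j$-short edge from $Z$ to a live vertex is in $H_j$, so its head is in $Z$. This gives (R2).

By (R2), there are no $j$-short edges into $Z$ from blocks previously retired at $J$. The definition of the heights then gives (R4).

*Rule (R3).* Suppose that $v$ is live when $I_1(d(v))$ opens. By Lemma 2(3), it has received the offer $d(v)$. If this offer is bad, (A) applies. If it is good, $v$ has an opened key for as long as it is live. In either case $v$ is retired before the event ends. ∎

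Lemmas 2 and 6 show that the algorithm computes all distances correctly, for every outcome of the random choices.

**Lemma 7.** The expected number of promotions is $O(N/k)$. The total number $C$ of anchors ever created satisfies $\mathbb E[C]=O(N/K)$.

*Proof.* For a cell $J$ of level $j\ge2$, let $G_J$ consist of the vertices with $d\ge\operatorname{start}(J)$ and all $j$-short edges between them. This graph depends only on the input and $\sigma$. In particular, it is independent of the landmarks.

Consider a call Explore$(v)$ at $J$, with $v$ at stage $i$. We claim that every path in $G_J$ from $v$ to a landmark lies in $H$.

Its edges are uncut by (∗). Suppose that it contains a retired vertex $z$. By (R1) and (F1), $J\subseteq J(z)$. By (R2), the next vertex on the path is also retired. Continuing, the landmark was retired at a cell containing $J$. This is impossible, since landmarks retire only at level 1. The claim follows.

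By (H), no landmark is therefore within $h_i-1$ edges of $v$ in $G_J$.

Now suppose that $v$ is promoted. Then at least $k$ vertices are within $h_i-1$ edges of $v$ in $G_J$:

* If $i<S$, the search found $k$ vertices within $r\rho_i\le h_i-1$ edges.
* If $i=S$, then $v$ reaches at least $k$ vertices in $G_J$. They were either found by the search or lie in a chain of more than $k$ blocks. The nearest $k$ reachable vertices are within $k-1\le h_S-1$ edges.

So the first $k$ vertices of a fixed breadth-first search from $v$ in $G_J$ exist and contain no landmark. For a fixed pair $(v,J)$, this has probability at most $(1-1/K)^k\le e^{-K^2}$.

The proof of Lemma 6 showed that $d(v)\in J$. At most $NL\le N2^{3K}$ pairs satisfy this condition, and they do not depend on the landmarks. The expected number of promotions is thus at most $N2^{3K}e^{-K^2}=O(N/k)$.

Finally, there are $N/K$ landmarks in expectation, and $O(M/k)=O(N/K)$ overflow nodes. ∎

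## 6. Skipping idle events

We keep the events that may need work in a constant number of queues, and always jump to the earliest one.

Whenever a node becomes a root or a root changes its key, we examine it. If (B) or (C) applies, we put it on a worklist. Otherwise, if its key is finite, we schedule it as described below. Outdated entries in lists are discarded when encountered, in constant time each.

### 6.1 Near events and bad offers

An event is *near* if the parent of its cell is opened and not yet closed. There are at most $2BL=w^{O(1)}$ near events at any time. We keep the needed ones in a small set, each with a list.

A waiting vertex is filed under the opening of the largest unopened cell containing its key. This is a near event, found by one most-significant-bit computation. Unless the key changes, it is the first event at which (B) or (C) can apply to that vertex.

A retired, unsettled vertex $v$ with $\delta(v)\in J(v)$ is filed under the closing of $I_{j(v)-1}(\delta(v))$. This is also a near event. We do this at retirement and whenever the label decreases.

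Each block keeps its unsettled vertices in a small set ordered by label. During a closing, the filed vertices are grouped by height, with the nonempty heights in another small set. Thus all settling takes $O(N)$ time, apart from forest updates.

A bad offer $x$ to a live vertex is put in a Thorup queue under the opening of $I_1(x)$. The expected total cost is $O(KN/w)=O(N)$.

### 6.2 Anchors

An anchor may change its key many times, and we cannot pay for a queue deletion each time. Instead we distinguish cells by how many anchors they contain. Cells with many anchors are few, so requests for their children can be shared. Within a cell with few anchors, a small set suffices.

**Lemma 8.** All anchors can be scheduled in $O(M+KC)$ expected time.

*Proof.* Let $v(a)$ be the vertex to which anchor $a$ belongs. Let $b(a)$ be the least value of $\operatorname{end}(\operatorname{parent}(I))$ over all finite keys $I$ that $a$ has had as an anchor. The witness of a level-$\ell$ key uses only $(\ell+1)$-short edges. So (F2) gives
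$$d(v(a))<b(a).\tag{1}$$

*The structure.* Each anchor owns at most one *ticket*, which is a cell. Tickets are kept either in a small set $F$ of capacity $P=KLB$ or in a Thorup queue $Q$. A new ticket enters $F$. If $F$ overflows, its latest ticket moves to $Q$. An existing ticket can be changed to an earlier cell in place. When an anchor disappears, its ticket is deleted.

A hash table holds a counter and a list for each requested cell. To schedule $a$ with unopened key $I$:

1. If $\operatorname{start}(I)\ge b(a)$, or if $a$ has a ticket no later than $I$, stop.
2. Increment the counter of $I$. If it is now at most $K$, create or change the ticket of $a$ so that it equals $I$.
3. If the counter exceeds $K$, append $a$ to the list of $I$. On the first such append, insert $I$ in a second Thorup queue $Q'$.

When $I$ opens, remove all tickets equal to $I$ and examine their owners again. Also remove $I$ from $Q'$ if it is present. Anchors on its list whose key is still $I$ go on the worklist, and the other entries are discarded.

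*Correctness.* If $\operatorname{start}(I)\ge b(a)$, then (1) and (R3) show that $a$ disappears before $I$ opens. Otherwise, while its key is the unopened cell $I$, the anchor is on the list of $I$ or has a ticket no later than $I$. So no application of (B) is missed.

*Number of calls.* Between two changes of its key, an anchor is scheduled at most twice. The first call follows the change, and the second follows the removal of an older ticket. By Lemma 5 there are $O(M)$ calls.

Everything takes constant expected time per call, except deletions from $Q$ and $Q'$, which cost $O(K)$ each. Each entry of $Q'$ accounts for more than $K$ calls, so its deletions cost $O(M)$ in total. It remains to show that there are at most $3C$ deletions from $Q$.

At most $C$ of them occur because an anchor disappears.

Call a cell *crowded* if it contains $d(v(a))$ for at least $P$ of the $C$ anchors. There are at most $LC/P$ crowded cells of positive level. They have at most $BLC/P=C/K$ children. Each cell is assigned to a ticket at most $K$ times. Hence at most $C$ removed tickets have a crowded parent.

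Finally, suppose that a ticket $I$ of anchor $a$ is removed at the opening of $I$, and that the parent $J$ of $I$ is not crowded. We show that no subsequent ticket of $a$ enters $Q$.

Since $b(a)\le\operatorname{end}(J)$, every subsequent ticket of $a$ lies strictly inside $J$, by step 1 and (F1). Suppose that one of them were moved to $Q$. At that moment $F$ would hold $P+1$ tickets, none earlier than $I$ and none later than the moved ticket. All of them would lie strictly inside $J$.

By (1), each owner $a'$ would satisfy $d(v(a'))<\operatorname{end}(J)$. Since $v(a')$ is live, it would also satisfy $d(v(a'))\ge\operatorname{start}(J)$. Then $J$ would be crowded, a contradiction.

So this last case contributes at most one deletion from $Q$ per anchor. ∎

## 7. Proof of Theorem 1

Correctness follows from Lemmas 2 and 6. Recording the edge that made each vertex's least offer gives a shortest-path tree.

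Normalization takes $O(n+m)$ time. The remaining expected costs are as follows.

| Task | Expected time | Reference |
|---|---|---|
| Tables and initialization | $O(NS)$ | Section 4 |
| Searches that create pieces or retire sets | $O(M)$ | Section 4.1 |
| Searches that end in promotion | $O(N)$ | Lemma 7 |
| Forest and keys | $O(MD)$ | Lemma 5 |
| Witnesses for the $O(N)$ applications of (B) | $O(ND)$ | Lemma 5 |
| Near events, settling and bad offers | $O(M)$ | Section 6.1 |
| Scheduling anchors | $O(M)$ | Lemmas 7 and 8 |

The total is $O(MD)=O(Nr^6)$. Since $N=O(m+1)$ and $r=O(\log\log\log n)$, the expected running time is
$$O\big(n+m(\log\log\log n)^6\big).\qquad∎$$
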